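\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\GREEDY}{\textsf{GREEDY}}
\newcommand{\psum}{\sideset{}{'}\sum}
\newcommand{\step}[1]{\par\smallskip\noindent{\tiny\framebox{$#1$}}\ }
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dive}{div}

\title{High-Order Regularity for Hamilton--Jacobi Equations\\
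in Several Dimensions: Sharp Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a counterpart of the high-order regularity theorem of DeVore and
Lucier for convex Hamilton--Jacobi equations in dimension $d\ge2$. If a
Lipschitz initial datum has Besov smoothness $s>2$ in $L_q$, with
$q=\frac{ds-1}{s(s-1)}$, then the viscosity solution has smoothness $s$ in
$L_{1/s}$ at all later times. Neither integrability exponent can be improved.
The proof approximates the datum by a greedy algorithm and counts the algebraic
pieces of the resulting approximate solution on an average line. We deduce that
the exact worst-case rate of adaptive isotropic finite element approximation of
the gradient in $L_1$ is $\big(d-1+\frac1{s-1}\big)^{-1}$.
\end{abstract}

%======================================================================
\section{Introduction}\label{S:intro}
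%======================================================================

Let $H\in C^\infty(\R^d)$, $d\ge2$, have a positive definite Hessian, and let
$u_0$ be Lipschitz and $\Z^d$-periodic. We determine how much of the smoothness
of $u_0$ is inherited by the viscosity solution of
\begin{equation}\label{HJ}
\partial_t u+H(\nabla u)=0\quad\text{in }\R^d\times(0,\infty),
\qquad u(\cdot,0)=u_0 .
\end{equation}
Since $\nabla u$ develops jumps, no more than two derivatives of $u$ survive in
$L_p$ for $p\ge1$. Higher smoothness can only be measured in Besov spaces
$B^s_\theta(L_p)$ with $p<1$. These are the spaces that govern adaptive
approximation \cite{DeV,BDDP,GM}.

For $d=1$ the derivative $\partial_xu$ solves a scalar conservation law, and the
theory is classical. Following Lucier \cite{Lu86,Lu88}, DeVore and Lucier
\cite{DL90} proved that the property
\begin{equation}\label{DL}
\partial_xu\in BV\cap B^{s-1}_{1/s}(L_{1/s})
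\end{equation}
persists in time, however large $s$ is. Consequently, $N$ polynomial pieces
approximate $\partial_xu$ in $L_1$ with error $O(N^{-(s-1)})$ even after shocks
have formed. A version for the Hausdorff distance is given in \cite{CCP}.
DeVore and Lucier later showed that multidimensional conservation laws have no
invariant Besov space of this kind \cite{DL96}.

For \eqref{HJ} with $d\ge2$, semiconcavity gives $\nabla u\in BV$ \cite{CS},
which corresponds to the approximation rate $N^{-1/d}$. It is also known that
$\nabla u\in SBV$ at all but countably many times \cite{BDR}, and that for smooth
data the closure of the singular set is rectifiable \cite{CMS}. These results do
not bound derivatives of order above two. To our knowledge, it has remained open
whether smoothness of higher order propagates in any Besov space, and whether
regular data improve the rate $N^{-1/d}$. We answer both questions, with sharp
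exponents.

The proof in \cite{DL90} approximates the datum by $N$ polynomial pieces,
observes that the corresponding solution has $O(N)$ algebraic pieces, and
applies an inverse estimate. The middle step breaks down for $d\ge2$. The
solution is a lower envelope of $N$ local solutions, and a multivariate envelope
of $N$ functions may have many more than $N$ cells \cite{SA}. Moreover, a very
small cube $Q$ may influence a region of unit diameter.

We therefore count pieces along lines. The datum is resolved by the following
algorithm, in which $\zeta(Q)$ measures the uniform error of polynomial
approximation of $u_0$ near the dyadic cube $Q$.

\medskip\noindent
{\bf \GREEDY:} Given $\eps>0$, let $\cP$ consist of the unit cubes.
\begin{quote}
1. If $\zeta(Q)\le\eps$ for all $Q\in\cP$, return $\cP$.\\
2. Replace each $Q\in\cP$ with $\zeta(Q)>\eps$ by its $2^d$ children and repeat.
\end{quote}
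The characteristics issuing from $Q$ end in a ball whose radius $D_Q$ is
controlled by the error of \emph{affine} approximation of $u_0$. We show that an
average line meets $O(\sum_{Q\in\cP}D_Q^{d-1})$ pieces of the solution, up to a
term of lower order. The problem thus reduces to summing products of $\zeta(Q)$
and $D_Q$ over the dyadic tree, and scaling dictates the exponents
\begin{equation}\label{exponents}
\tau:=\frac1s,\qquad
q:=\frac1s+\frac{d-1}{s-1}=\frac{ds-1}{s(s-1)} .
\end{equation}

The first of our three results, established in \S\ref{S:propagation}, is the
\emph{propagation of regularity} without loss of derivatives:
\begin{quote}\em
Let $s>2$. If $u_0\in W^1_\infty\cap B^s_\tau(L_q)$, then for every $t>0$
\[
u(\cdot,t)\in B^s_\infty(L_\tau),\qquad
\nabla u(\cdot,t)\in B^{s-1}_\infty(L_\tau).
\]
\end{quote}
Setting $d=1$ in \eqref{exponents} gives $q=\tau$, the exponent in \eqref{DL}.
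We also treat smooth Tonelli Hamiltonians $H(x,\xi)$, for which we obtain the
same conclusion with $s$ replaced by any smaller number.

The second result, in \S\ref{S:optimality}, is the \emph{optimality of both
exponents}:
\begin{quote}\em
Let $H(\xi)=|\xi|^2/2$. There is $u_0\in B^s_\tau(L_\infty)$ such that
$u(\cdot,1)\notin B^s_\infty(L_p)$ for all $p>\tau$. For each $q'<q$ there is
$u_0\in W^1_\infty\cap B^s_\tau(L_{q'})$ such that
$u(\cdot,1)\notin B^s_\infty(L_p)$ for all $p>0$.
\end{quote}
Since $q>\tau$ for $d\ge2$, no Besov space of order $s>2$ is invariant, and the
change of integrability in the first result is unavoidable. We make no claim of
optimality for the third indices $\tau$ and $\infty$.

The third result, in \S\ref{S:rates}, identifies the \emph{rate of adaptive
approximation}:
\begin{quote}\em
Let $u_0\in W^1_\infty\cap B^s_\tau(L_q)$ and
\[
\nu_*:=\Big(d-1+\frac1{s-1}\Big)^{-1}.
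\]
For every $\nu<\nu_*$, finite elements on $N$ adaptively chosen shape regular
simplices approximate $\nabla u(\cdot,t)$ in $L_1$ with error $O(N^{-\nu})$.
This fails for $\nu>\nu_*$, even if $u_0\in B^s_\tau(L_\infty)$.
\end{quote}
The exponent $\nu_*$ increases from the $BV$ rate $1/d$ at $s=2$ to the rate
$1/(d-1)$ of a single smooth shock as $s\to\infty$. For $d=1$ the formula returns
the rate $s-1$ of \cite{DL90}. The statement concerns best approximation; we do
not analyze a numerical scheme.

We fix notation and recall the Hopf--Lax formula in \S\ref{S:prelim}. We study
\GREEDY\ in \S\ref{S:greedy} and count pieces along lines in \S\ref{S:lines}.
The three results occupy \S\S\ref{S:propagation}--\ref{S:rates}. The inverse
estimates for semialgebraic functions used in \S\ref{S:propagation} do not
involve the equation, and we defer them to \S\ref{S:inverse}.

%======================================================================
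\section{Preliminaries}\label{S:prelim}
%======================================================================

From now on $d\ge2$, $s>2$ and $t>0$ are fixed, $r:=\lfloor s\rfloor+1\ge3$, and
$\tau,q$ are given by \eqref{exponents}. We abbreviate $u=u(\cdot,t)$ and
normalize $u_0(0)=0$. The constants hidden in $\ls$, $\gs$ and $\approx$ may
depend on $d,s,t,H$, on the Lipschitz constant $L_0$ of $u_0$, and on any other
exponents that have been fixed.

\subsection{Besov Spaces}

Let $\Omega:=(0,1)^d$. For a periodic function $f$, $0<\alpha<r$ and
$0<p,\theta\le\infty$, we set
\[
\omega_r(f,\delta)_p:=\sup_{|h|\le\delta}\|\Delta_h^rf\|_{L_p(\Omega)},
\qquad
|f|_{B^\alpha_\theta(L_p)}:=
\big\|\big(2^{j\alpha}\omega_r(f,2^{-j})_p\big)_{j\ge0}\big\|_{\ell_\theta},
\]
where $\Delta_h^r$ is the $r$-th forward difference. The space
$B^\alpha_\theta(L_p)$ grows when $\alpha$ or $p$ decreases and when $\theta$
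increases. If $\theta\le\min\{1,p\}$, the $\theta$-th power of the seminorm is
subadditive.

A \emph{dyadic cube} is a set $Q=2^{-j}(k+[0,1)^d)$ with $j\ge0$ and $k\in\Z^d$.
We write $\delta_Q=2^{-j}$ for its side and $y_Q$ for its center. The closed
concentric cube of side $K\delta_Q$ is denoted by $Q^*$, where $K\ge3$ is fixed
in \eqref{K}. Note that $Q_1\subset Q_2$ implies $Q_1^*\subset Q_2^*$. A primed
sum runs only over cubes contained in $[0,1)^d$.

Let $E_m(f,Q^*)$ be the distance in $L_\infty(Q^*)$ from $f$ to the polynomials
of degree $\le m$. Since $d\ge2$, we have $sq>d$. In this range the
characterization of Besov spaces by local oscillations \cite[Theorem 3.5.1]{Tr}
holds with the uniform norm. For continuous periodic $f$ it yields
\begin{equation}\label{osc}
\sum_{j\ge0}\Big(\psum_{\delta_Q=2^{-j}}|Q|\,
\big(\delta_Q^{-s}E_{r-1}(f,Q^*)\big)^q\Big)^{\tau/q}
\ls\|f\|_{L_q(\Omega)}^\tau+|f|_{B^s_\tau(L_q)}^\tau .
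\end{equation}
We measure the datum by $\cN:=1+|u_0|_{B^s_\tau(L_q)}$.

\subsection{The Hopf--Lax Formula}\label{S:HL}

We refer to \cite{CS} for the standard facts in this subsection. The solution is
$L_0$-Lipschitz in $x$, so it depends only on the values of $H$ in the ball
$|\xi|\le L_0$. We may therefore assume that $H$ is uniformly convex and
quadratic outside a compact set. To arrange this, multiply $H$ by a cutoff that
equals one for $|\xi|\le L_0+1$, and add a large multiple of $g(|\xi|^2)$. Here
$g$ is smooth and convex, vanishes on $[0,L_0^2]$, is positive beyond, and is
eventually affine.

With $H^*$ the Legendre transform of $H$, the function $c(z):=tH^*(z/t)$ is then
smooth, its derivatives of order $\ge2$ are bounded, and
$\lambda I\le D^2c\le\Lambda I$ for some $0<\lambda\le\Lambda$. We set
\begin{equation}\label{K}
K:=4\sqrt d\,\Lambda/\lambda .
\end{equation}
The Hopf--Lax formula reads
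\begin{equation}\label{HL}
u(x)=\min_{y\in\R^d}\big\{u_0(y)+c(x-y)\big\}.
\end{equation}
Let $M(x)$ be the set of minimizers. The graph of $M$ is closed, and
$|x-y|\ls1$ for $y\in M(x)$. For such $y$, the function $u_0(y)+c(\cdot-y)$
touches $u$ from above at $x$.

It follows that $u-\Lambda|\cdot|^2/2$ is concave, so $\nabla u\in BV_{\rm loc}$.
Wherever $u$ is differentiable, $M(x)$ is a single point $Y(x)$, determined by
\begin{equation}\label{Y}
\nabla u(x)=\nabla c\big(x-Y(x)\big).
\end{equation}
Since $\nabla c$ has a Lipschitz inverse, $Y\in BV_{\rm loc}$ as well.

%======================================================================
\section{Greedy Approximation of the Datum}\label{S:greedy}
%======================================================================

We attach two local quantities to each dyadic cube:
\begin{equation}\label{zetaD}
\zeta(Q):=E_{r-1}(u_0,Q^*)+\delta_Q^r,
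\qquad
D_Q:=\delta_Q+\delta_Q^{-1}E_1(u_0,Q^*).
\end{equation}
The Lipschitz bound gives $\zeta(Q)\ls\delta_Q$ and $D_Q\ls1$. In particular,
\GREEDY\ terminates. Let $\eps_0\approx1$ be the value of $\zeta$ on the unit
cubes, let $\eps_k:=2^{-k}\eps_0$, and let $\cP_k$ be the periodic partition of
$\R^d$ that \GREEDY\ returns for the tolerance $\eps_k$.

\subsection{Domains of Influence}

\begin{lemma}[Domain of influence]\label{L:influence}
For each dyadic cube $Q$, the set $\{x: M(x)\cap Q\neq\emptyset\}$ is contained
in an open ball $B_Q$ of radius $\ls D_Q$.
\end{lemma}
\begin{proof}
Let $y\in M(x)\cap Q$ and $\xi:=\nabla c(x-y)$. Minimality of $y$ gives
\begin{equation}\label{subgradient}
u_0(y+z)-u_0(y)\ge\xi\cdot z-C|z|^2\qquad\text{for }|z|\le1,
\end{equation}
with $C=\Lambda/2$. Let $\xi_Q$ be the slope of a best affine approximation of
$u_0$ on $Q^*$. If $|z|=\delta_Q$, then $y+z\in Q^*$, and the left-hand side of
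\eqref{subgradient} is at most $\xi_Q\cdot z+2E_1(u_0,Q^*)$. Choosing $z$
parallel to $\xi-\xi_Q$, we find $|\xi-\xi_Q|\ls D_Q$. Thus $(y,\xi)$ ranges
over a set of diameter $\ls D_Q$, and $x=y+(\nabla c)^{-1}(\xi)$ is a Lipschitz
function of $(y,\xi)$.
\end{proof}

To compare $D_Q$ with $\zeta$, we introduce the functions
\[
g_j:=\sum_{\delta_Q=2^{-j}}\delta_Q^{-s}\zeta(Q)\,\mathbf 1_Q,
\qquad g:=\sup_{j\ge0}g_j\ge1 .
\]
The latter is a maximal function of the type studied in \cite{DS}. From
\eqref{osc}, $r>s$ and $q\ge\tau$ we obtain
\begin{equation}\label{g-bounds}
\sum_{j\ge0}\|g_j\|_{L_q(\Omega)}^\tau\ls\cN^\tau,
\qquad
\|g\|_{L_q(\Omega)}\le\Big(\sum_{j\ge0}\|g_j\|_{L_q(\Omega)}^q\Big)^{1/q}\ls\cN .
\end{equation}
The next lemma is a discrete pointwise interpolation inequality in the spirit
of \cite{MS}.

\begin{lemma}[Pointwise interpolation]\label{L:interp}
We have $D_Q\ls\delta_Q\,g(y)^{1/(s-1)}$ for all $y\in Q$.
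\end{lemma}
\begin{proof}
We may assume $g(y)<\infty$. Let $\delta_Q=2^{-j}$, and let $m\ge0$ be the least
integer with $2^{m(s-1)}\ge g(y)$. Then $2^m\le2g(y)^{1/(s-1)}$, so it suffices
to prove
\begin{equation}\label{E1}
E_1(u_0,Q^*)\ls2^{m-2j}.
\end{equation}
If $j\le m$, this follows from the Lipschitz bound $E_1(u_0,Q^*)\ls2^{-j}$.

Let $j>m$. Denote by $Q_i$ the dyadic cube of side $2^{-i}$ that contains $y$,
and by $P_i$ a best approximation of $u_0$ on $Q_i^*$ of degree $\le r-1$. Its
error is at most $2^{-is}g(y)$. The Lipschitz bound also gives
$\|P_m-u_0(y)\|_{L_\infty(Q_m^*)}\ls2^{-m}$. By Markov's inequality,
\[
\|D^2P_m\|_{L_\infty(Q_m^*)}\ls2^m,
\qquad
\|D^2(P_{i+1}-P_i)\|_{L_\infty(Q_{i+1}^*)}\ls2^{-i(s-2)}g(y).
\]
Since $s>2$ and $2^{-m(s-2)}g(y)\le2^m$, summation over $m\le i<j$ yields
$\|D^2P_j\|_{L_\infty(Q^*)}\ls2^m$. Hence
$E_1(u_0,Q^*)\ls2^{-js}g(y)+2^{m-2j}$, which implies \eqref{E1}.
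\end{proof}

\subsection{Complexity of the Partitions}

Greedy partitions go back to Birman and Solomyak \cite{BS}; see \cite{BDDP} for
Besov spaces. Here we must weight each cube by $D_Q^{d-1}$. This produces
products of scale-invariant local quantities, which we accumulate by H\"older's
inequality, as is done for the oscillation in \cite[\S7]{BCMMN}.

\begin{proposition}[Weighted complexity of \GREEDY]\label{P:greedy}
There holds
\begin{equation}\label{weighted}
\sum_{k\ge0}\eps_k^\tau\psum_{Q\in\cP_k}D_Q^{d-1}\ls\cN^q .
\end{equation}
\end{proposition}
\begin{proof}
\step{1} The partition $\cP_0$ consists of the unit cubes and contributes
$\ls1$. If $k\ge1$ and $Q\in\cP_k$, the parent $\widehat Q$ of $Q$ satisfies
$\zeta(\widehat Q)>\eps_k$ and $D_Q\le2D_{\widehat Q}$. The sum of $\eps_k^\tau$
over all $k$ with $\eps_k<\zeta(\widehat Q)$ is $\ls\zeta(\widehat Q)^\tau$. It
therefore suffices to bound
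\[
\Sigma:=\psum_{Q}\zeta(Q)^\tau D_Q^{d-1},
\]
where the sum runs over dyadic cubes of all sizes.

\step{2} Since $s\tau=1$, we have $\delta_Q^{s\tau}\delta_Q^{d-1}=|Q|$. Lemma
\ref{L:interp} (pointwise interpolation) gives
\[
\Sigma=\psum_Q|Q|\,\Big(\frac{\zeta(Q)}{\delta_Q^s}\Big)^\tau
\Big(\frac{D_Q}{\delta_Q}\Big)^{d-1}
\ls\sum_{j\ge0}\int_\Omega g_j^\tau\,g^{\frac{d-1}{s-1}} .
\]
By \eqref{exponents}, the two exponents in the integral add up to $q$.
H\"older's inequality and \eqref{g-bounds} thus yield
\[
\Sigma\ls\|g\|_{L_q(\Omega)}^{\frac{d-1}{s-1}}
\sum_{j\ge0}\|g_j\|_{L_q(\Omega)}^\tau\ls\cN^q .
\qedhere
\]
\end{proof}

%======================================================================
\section{Approximation of the Solution along Lines}\label{S:lines}
%======================================================================

Among the lines of a given direction, those that meet $B_Q$ have measure
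$\ls D_Q^{d-1}$. Along such a line, however, the minimizer may leave $Q$ and
return many times. We now show that the returns from outside $Q^*$ are bounded
on average.

\subsection{A Localized Variation Estimate}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on
$[2,\infty)$. We define
\[
\Theta_Q(x,y):=\chi\Big(\frac{|\nabla c(x-y_Q)-\nabla c(x-y)|}
{\sqrt d\,\Lambda\,\delta_Q}\Big),
\qquad
\chi_Q(x):=\Theta_Q\big(x,Y(x)\big).
\]
The numerator lies between $\lambda|y-y_Q|$ and $\Lambda|y-y_Q|$. In view of
\eqref{K}, this implies
\begin{equation}\label{Theta}
\Theta_Q(x,y)=1\quad\text{if }y\in Q,
\qquad
\Theta_Q(x,y)=0\quad\text{if }y\notin\inte Q^* .
\end{equation}
A direct application of the chain rule to $\chi_Q$ costs a factor
$\delta_Q^{-1}$. The next lemma removes it.

\begin{lemma}[Localized variation]\label{L:variation}
For every dyadic cube $Q$ and every open ball $B$ of radius $R$, the total
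variation of $\chi_Q$ satisfies $|D\chi_Q|(B)\ls R^{d-1}+R^d$.
\end{lemma}
\begin{proof}
\step{1} Let $\delta:=\delta_Q$ and $\varphi:=c(\cdot-y_Q)-u$. By \eqref{Y}, we
have almost everywhere
\[
\chi_Q=\chi\Big(\frac{|\nabla\varphi|}{\sqrt d\,\Lambda\delta}\Big),
\qquad
|\nabla\varphi|\ge\lambda|Y-y_Q| .
\]
The function $\varphi$ is semiconvex. Hence the singular part of the measure
$D^2\varphi$ is positive semidefinite, and by Alexandrov's theorem the density
of its absolutely continuous part is the pointwise Hessian. At a point $x$ of
twice differentiability, the touching property gives $D^2u(x)\le D^2c(x-Y(x))$.
As $D^3c$ is bounded, we infer $D^2\varphi(x)\ge-C|Y(x)-y_Q|\,I$. Altogether,
\begin{equation}\label{semiconvex}
D^2\varphi\ge-C_0|\nabla\varphi|\,I
\end{equation}
in the sense of distributions, with $C_0$ independent of $Q$.

\step{2} Let $\varphi_\eta$ and $m_\eta$ be the standard mollifications of
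$\varphi$ and $|\nabla\varphi|$. We set
\[
S_\eta:=D^2\varphi_\eta+C_0m_\eta I,
\qquad
b_\eta:=\big(\delta^2+|\nabla\varphi_\eta|^2\big)^{1/2},
\qquad
\chi_\eta:=\chi\Big(\frac{|\nabla\varphi_\eta|}{\sqrt d\,\Lambda\delta}\Big).
\]
The matrix $S_\eta$ is positive semidefinite by \eqref{semiconvex}. Let $A_\eta$
be the Jacobian of $\xi\mapsto\xi/(\delta^2+|\xi|^2)^{1/2}$ at
$\xi=\nabla\varphi_\eta$. It is symmetric, with eigenvalues between
$\delta^2b_\eta^{-3}$ and $b_\eta^{-1}$. Consequently,
\[
0\le\tr(A_\eta S_\eta)\le
\dive\frac{\nabla\varphi_\eta}{b_\eta}+C_0d\,\frac{m_\eta}{b_\eta}.
\]
Where $\nabla\chi_\eta\ne0$ we have $b_\eta\approx\delta$, so that
$\tr S_\eta\ls\delta\tr(A_\eta S_\eta)$ and
\[
|\nabla\chi_\eta|\ls\delta^{-1}|D^2\varphi_\eta|
\ls\delta^{-1}\big(\tr S_\eta+m_\eta\big)
\ls\tr(A_\eta S_\eta)+\frac{m_\eta}{b_\eta}.
\]

\step{3} We integrate over $B$. Since $|\nabla\varphi_\eta|\le b_\eta$, the
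divergence theorem gives
\[
\int_B|\nabla\chi_\eta|\ls R^{d-1}+\int_B\frac{m_\eta}{b_\eta}.
\]
The last integrand is bounded uniformly in $\eta\le1$, and as $\eta\to0$ it
converges almost everywhere to
$|\nabla\varphi|/(\delta^2+|\nabla\varphi|^2)^{1/2}\le1$. Moreover,
$\chi_\eta\to\chi_Q$ in $L_1(B)$. Dominated convergence and the lower
semicontinuity of the total variation give the assertion.
\end{proof}

\subsection{Counting Pieces}\label{S:counting}

Given a unit vector $e$, we cover $\Omega$ by the segments
\[
x_z(\sigma):=z+\sigma e,\qquad
\sigma\in J:=[-\sqrt d,\sqrt d+1],\qquad
z\in Z_e:=\{z\perp e:|z|\le\sqrt d\}.
\]
On each segment we replace the functions in \eqref{HL} by local polynomials.
This reduction of smooth problems to semialgebraic ones is a device of Yomdin;
see \cite{YC}.

\begin{definition}[Elementary functions]
A function of $\sigma\in\R$ is \emph{elementary of order $m$} if it has the form
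$\min_{y\in[0,1]^m}P(\sigma,y)$ with a polynomial $P$ of degree $\le m$. A
function on $J$ has $n$ \emph{pieces of order $m$} if $J$ splits into $n$
intervals, in the interior of each of which it coincides with such a function.
\end{definition}

\begin{proposition}[Approximation along lines]\label{P:lines}
For each unit vector $e$ and each $k\ge0$ there is a measurable function $n_k$
on $Z_e$ with
\begin{equation}\label{nk}
\int_{Z_e}n_k(z)\,dz\ls\eps_k^{-1/r}+\psum_{Q\in\cP_k}D_Q^{d-1}
\end{equation}
and the following property. For almost every $z$ there is a function $W$ with at
most $n_k(z)$ pieces of order $\max\{d,r\}$ such that
$\|u\circ x_z-W\|_{L_\infty(J)}\ls\eps_k$.
\end{proposition}
\begin{proof}
\step{1} We recall two facts about $BV$ functions \cite[\S3.2, \S3.11]{AFP}. If
$f\in BV(B)$, then almost every slice $f\circ x_z$ is of class $BV$, and the
integral over $z$ of the variations of the slices is at most $|Df|(B)$. In one
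variable, the variation equals the pointwise variation of the right-continuous
representative.

For almost every $z$, let $Y_z$ be the right-continuous representative of
$Y\circ x_z$. Since the graph of $M$ is closed, $Y_z(\sigma)\in M(x_z(\sigma))$
for \emph{every} $\sigma$. The function
\[
\chi_{Q,z}(\sigma):=\Theta_Q\big(x_z(\sigma),Y_z(\sigma)\big)
\]
is the right-continuous representative of $\chi_Q\circ x_z$. Let $v_Q(z)$ be
zero if the line $x_z(\R)$ misses $B_Q$. Otherwise, let $v_Q(z)$ be one plus the
pointwise variation of $\chi_{Q,z}$ on the interval $x_z^{-1}(B_Q)$. Lemmas
\ref{L:influence} and \ref{L:variation}, together with $D_Q\ls1$, give
\begin{equation}\label{vQ}
\int_{Z_e}v_Q(z)\,dz\ls D_Q^{d-1}.
\end{equation}

\step{2} Let $\sigma_0:=\min J$. Given $\sigma_i<\max J$, let $Q_i\in\cP_k$ be
the cube that contains $Y_z(\sigma_i)$, and set
\[
\sigma_{i+1}:=\inf\{\sigma>\sigma_i:\ Y_z(\sigma)\notin\inte Q_i^*\}.
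\]
We stop once $\sigma_{i+1}\ge\max J$. Right continuity implies
$\sigma_{i+1}>\sigma_i$, and $Y_z(\sigma_{i+1})\notin\inte Q_i^*$ whenever
$\sigma_{i+1}$ is finite.

Suppose that $Q_i=Q_{i'}=Q$ with $i<i'$. By \eqref{Theta}, the function
$\chi_{Q,z}$ takes the values $1,0,1$ at $\sigma_i,\sigma_{i+1},\sigma_{i'}$.
The first and last of these points lie in the interval $x_z^{-1}(B_Q)$ by Lemma
\ref{L:influence}, and hence so does the middle one. Each return to $Q$ thus
adds at least $2$ to the variation, and $Q$ occurs at most $v_Q(z)$ times among
the $Q_i$.

All the $Q_i$ lie in a fixed bounded set. Therefore the construction stops for
almost every $z$, and the number of steps is at most the sum of $v_Q(z)$ over
the cubes of $\cP_k$ in that set.

\step{3} We cut $J$ at the points $\sigma_i$ and at the points of a grid of
spacing $\eps_k^{1/r}$. By \eqref{vQ} and periodicity, the number of resulting
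intervals is bounded by a function $n_k$ that satisfies \eqref{nk}.

Let $I\subset[\sigma_i,\sigma_{i+1})$ be one of these intervals and $Q:=Q_i$.
For $\sigma\in I$ the minimizer $Y_z(\sigma)$ belongs to $Q^*$, whence
\[
u(x_z(\sigma))=\min_{y\in Q^*}\big\{u_0(y)+c(x_z(\sigma)-y)\big\}.
\]
Since $\zeta(Q)\le\eps_k$, the datum $u_0$ is within $\eps_k$ of a polynomial of
degree $<r$ on $Q^*$, and $\delta_Q\le\eps_k^{1/r}$. The argument of $c$ thus
ranges over a set of diameter $\ls\eps_k^{1/r}$, on which $c$ is within
$C\eps_k$ of a Taylor polynomial of degree $r-1$. Substituting both polynomials
changes the minimum by $\ls\eps_k$ and defines $W$ on $I$.
\end{proof}

%======================================================================
\section{Propagation of Regularity}\label{S:propagation}
%======================================================================

\subsection{Hamiltonians Independent of $x$}

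Proposition \ref{P:criterion} below converts bounds on the average number of
pieces into Besov regularity. With it, the first result of \S\ref{S:intro}
follows at once.

\begin{theorem}[Propagation of Besov regularity]\label{T:main}
Let $d\ge2$, $s>2$, and let $\tau,q$ be given by \eqref{exponents}. Let
$H\in C^\infty(\R^d)$ have a positive definite Hessian, and let
$u_0\in W^1_\infty\cap B^s_\tau(L_q)$ be periodic. For every $t>0$, the viscosity
solution of \eqref{HJ} satisfies
\[
|u(\cdot,t)|_{B^s_\infty(L_\tau)}+|\nabla u(\cdot,t)|_{B^{s-1}_\infty(L_\tau)}
\le C\big(1+|u_0|_{B^s_\tau(L_q)}\big)^{sq},
\]
where $C$ depends only on $d,s,t,H$ and the Lipschitz constant of $u_0$.
\end{theorem}
\begin{proof}
Since $\tau>1/r$, Propositions \ref{P:lines} (approximation along lines) and
\ref{P:greedy} (weighted complexity of \GREEDY) give
\[
\sum_{k\ge0}\eps_k^\tau\int_{Z_e}n_k(z)\,dz
\ls\sum_{k\ge0}\eps_k^{\tau-1/r}+\cN^q\ls\cN^q,
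\]
uniformly in $e$. We apply Proposition \ref{P:criterion} with $\alpha=s$.
\end{proof}

\subsection{Tonelli Hamiltonians}

Let now $H=H(x,\xi)$ be smooth and periodic in $x$, with $D^2_\xi H$ positive
definite and $H/|\xi|\to\infty$ uniformly as $|\xi|\to\infty$. This covers
Riemannian and mechanical Hamiltonians. We use the following classical facts
\cite{CS}, \cite[\S5]{CC}, \cite[Chapter 4]{Maz}.
\begin{enumerate}
\item[(i)] The viscosity solution $u=u(\cdot,t)$ is Lipschitz and semiconcave.
Its value $u(x)$ is the minimum of $u_0(X(0))$ plus the action of $X$, over all
curves $X:[0,t]\to\R^d$ with $X(t)=x$. Optimal curves are projections of orbits
of the Hamiltonian flow.
\item[(ii)] Given $v>0$, for all sufficiently small $t'>0$ the least action
$\cA(y,x)$ of a curve joining $y$ to $x$ in time $t'$ is smooth in the region
$|x-y|<3vt'$.
\end{enumerate}
The action over the whole interval $[0,t]$ need not be smooth, so Lemma
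\ref{L:variation} is not available. We replace it by the Davenport--Schinzel
bound \cite{SA}. If a sequence on $N$ symbols has no equal neighbors, and its
alternating subsequences $a,b,a,b,\dots$ have bounded length, then the sequence
has length $\ls N^{1+\eta}$ for every $\eta>0$.

\begin{theorem}[Tonelli Hamiltonians]\label{T:Tonelli}
Let $H(x,\xi)$ be as above and let $u_0\in W^1_\infty\cap B^s_\tau(L_q)$. Then
$u(\cdot,t)\in B^\alpha_\infty(L_{1/\alpha})$ and
$\nabla u(\cdot,t)\in B^{\alpha-1}_\infty(L_{1/\alpha})$ for all $2<\alpha<s$ and
$t>0$.
\end{theorem}
\begin{proof}
We take $K=3$. Proposition \ref{P:greedy} concerns only $u_0$ and remains valid.

\step{1} Let $X$ be optimal for $x$, with initial point $y$ and initial momentum
$\xi$. We perturb $X$ by the affine function of time that equals $z$ at time $0$
and vanishes at time $t$. By the Euler--Lagrange equation, the action changes by
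$-\xi\cdot z+O(|z|^2)$. This gives \eqref{subgradient}, and hence $|\xi|\le L_0$.

By conservation of energy, all optimal curves have speed at most some $v>0$, so
the constant in \eqref{subgradient} is uniform. Furthermore, $x$ is a Lipschitz
function of $(y,\xi)$ through the flow. Lemma \ref{L:influence} therefore holds
with the same proof, $M(x)$ being the set of initial points of optimal curves.

\step{2} We choose an integer $m$ such that (ii) holds with $t'=t/m$. Then
\begin{equation}\label{chain}
u(x)=\min_{y_0,\dots,y_{m-1}}
\Big\{u_0(y_0)+\sum_{i=0}^{m-1}\cA(y_i,y_{i+1})\Big\},\qquad y_m:=x,
\end{equation}
and optimal chains satisfy $|y_{i+1}-y_i|\le vt'$. We fix a segment $x_z(J)$ and
let $\mu_k(z)$ be the number of $Q\in\cP_k$, within the fixed bounded set that
contains all relevant chains, for which $B_Q$ meets the segment. Proposition
\ref{P:greedy} gives
\[
\int_{Z_e}\mu_k(z)\,dz\ls\cN^q\eps_k^{-\tau}.
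\]
We also have $\mu_k\ls\eps_k^{-d}$, because $\zeta(Q)\ls\delta_Q$ forces the
cubes of $\cP_k$ to have sides $\gs\eps_k$.

\step{3} Let $r'\ge r$ be an integer, let $k$ be large, and put
$\delta:=\eps_k^{1/r'}$. The cubes of $\cP_k$ have sides $\le\delta$. We cut $J$
into $\ls\delta^{-1}$ intervals $I$ of length $\le\delta$. For each $I$ we
consider the closed boxes
\[
G=\overline Q\times G_1\times\dots\times G_{m-1},
\]
with $Q\in\cP_k$ and $G_i$ taken from a grid of spacing $\delta$, that contain
an optimal chain with $y_0\in Q$ for some point of $x_z(I)$. Their number is
$\ls\mu_k(z)\delta^{-dm}$.

By (ii), the sum in \eqref{chain} has bounded derivatives on $G\times x_z(I)$.
We replace it by a Taylor polynomial of degree $r'-1$, replace $u_0$ by its best
polynomial approximation on $Q^*$, and minimize over $G$. This gives an
elementary function $W_G$ whose order does not depend on $k$. On $I$ we have
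$W_G\ge u\circ x_z-C\eps_k$, and $W_G\le u\circ x_z+C\eps_k$ wherever $G$
contains an optimal chain. Thus $W:=\min_GW_G$ is within $C\eps_k$ of
$u\circ x_z$.

\step{4} We order the boxes and label each $\sigma\in I$ by the first box that
attains the minimum. By Lemma \ref{L:finite}, the sign of $W_G-W_{G'}$ changes a
bounded number of times. The Davenport--Schinzel bound therefore applies to the
sequence of labels, and $W$ has at most
\[
n_k(z):=C\delta^{-1}\big(\mu_k(z)\delta^{-dm}\big)^{1+\eta}
\ls\eps_k^{-\eta'}\mu_k(z)
\]
pieces on $J$. Here $\eta'=d\eta+(1+dm(1+\eta))/r'$, and we choose $\eta$ and
$r'$ so that $\eta'<1/\alpha-\tau$. For the finitely many remaining $k$ we take
$W$ constant. Then $\sum_k\eps_k^{1/\alpha}\int_{Z_e}n_k\ls\cN^q$, and
Proposition \ref{P:criterion} applies.
\end{proof}

%======================================================================
\section{Optimality of the Exponents}\label{S:optimality}
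%======================================================================

In this section $H(\xi)=|\xi|^2/2$ and $t=1$. With $V:=u_0+|\cdot|^2/2$, formula
\eqref{HL} becomes $u=|\cdot|^2/2-V^*$. Both counterexamples use a periodic
ripple whose wavelength is changed by the evolution.

\subsection{Periodic Ripples}

Let $\beta\in C_c^\infty(-\frac14,\frac14)$ be even and nonincreasing on
$[0,\infty)$, with $\int\beta=1$. We define $\Psi$ by
$\Psi''=\sum_{k\in\Z}\beta(\cdot-k)$ and $\Psi(0)=\Psi'(0)=0$, and set
\[
\psi(y):=\Psi(y)-\frac{y^2}2,
\qquad
\Pi(x):=\min_{y\in\R}\Big\{\psi(y)+\frac{(x-y)^2}2\Big\}=\frac{x^2}2-\Psi^*(x).
\]
The function $\psi$ is smooth, even and $1$-periodic. On $[0,\frac12]$ the
derivative $\Psi'$ is concave and not affine, with $\Psi'(\frac12)=\frac12$.
Hence $\psi'>0$ on $(0,\frac12)$, and $\psi>0$ outside $\Z$. It follows that
$\Pi$ is $1$-periodic with $\Pi(0)=0<\Pi(\frac12)$. Moreover, $\Pi'$ jumps at
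$\frac12$, because $\Psi'=\frac12$ on $[\frac14,\frac34]$. We write
$x=(x_1,x')$.

\begin{lemma}[Modulus of a ripple]\label{L:ripple}
Suppose that $u-A\,\Pi\big((x_1-x_*)/w\big)$ is a polynomial of degree $\le2$ on
a box $S$ with sides $\le1$, whose side in the direction $x_1$ is at least
$2rw$. Then $\omega_r(u,w/2)_p\gs A|S|^{1/p}$ for $0<p<\infty$.
\end{lemma}
\begin{proof}
The $r$-th difference with step $\frac w2e_1$ annihilates the polynomial. By
periodicity, $\Delta_{1/2}^r\Pi=(-2)^{r-1}\Delta_{1/2}\Pi$, which is continuous
and not identically zero. We integrate its $p$-th power over the full periods in
the first half of $S$.
\end{proof}

\subsection{Two Counterexamples}

\begin{theorem}[Optimality of $\tau$ and $q$]\label{T:optimal}
Let $d\ge2$ and $s>2$.
\begin{enumerate}
\item[\rm(a)] There is a periodic $u_0$, belonging to $B^s_\theta(L_\infty)$ for
all $\theta>0$, such that $u\notin B^s_\infty(L_p)$ for all $p>\tau$.
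\item[\rm(b)] For every $q'<q$ there is a periodic Lipschitz $u_0$, belonging to
$B^s_\theta(L_{q'})$ for all $\theta>0$, such that $u\notin B^s_\infty(L_p)$ for
all $p>0$.
\end{enumerate}
\end{theorem}

It suffices to consider $\theta\le\tau$ and $p<\infty$. We set
$\gamma_j:=2^{-\sqrt j}$ for $j\ge j_0$, with $j_0$ large. This sequence belongs
to every $\ell_\theta$ and is of size $2^{o(j)}$.

\begin{proof}[Proof of {\rm(a)}]
The datum depends only on the first variable, which we call $y$. The example is
thus one-dimensional, and is a relative of the non-invariance results of
\cite{DL96}.

\step{1} Let
\[
\delta_j:=2^{-j},\qquad
\kappa_j:=\gamma_j\delta_j^{s-2},\qquad
w_j:=\kappa_j\delta_j,\qquad
m_j:=\lfloor\gamma_j/\delta_j\rfloor .
\]
We choose disjoint intervals
$I_j=y_j+\delta_j[-\frac12,m_j-\frac12]\subset(0,\frac12)$ and define on $[0,1]$
\[
F(y):=\beta_0(y)+\sum_{j\ge j_0}\kappa_j\sum_{k=0}^{m_j-1}
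\beta\Big(\frac{y-y_j}{\delta_j}-k\Big).
\]
Here $0\le\beta_0\in C_c^\infty(\frac12,1)$ is chosen so that $\int_0^1F=1$. We
extend $F$ periodically and let $u_0$ be a periodic solution of $u_0''=F-1$. Then
\[
\omega_r(u_0,\delta)_\infty\le\delta^2\,\omega_{r-2}(F,\delta)_\infty
\ls\delta^r+\delta^2\sum_j\kappa_j\min\big\{1,(\delta/\delta_j)^{r-2}\big\}.
\]
Since $2<s<r$, there is $\eta>0$ such that
$2^{is}\omega_r(u_0,2^{-i})_\infty\ls2^{-\eta i}+\sum_j\gamma_j2^{-\eta|i-j|}$.
Hence $u_0\in B^s_\theta(L_\infty)$.

\step{2} The function $V$ is convex because $V''=F\ge0$. On $I_j$ it differs
from $\kappa_j\delta_j^2\Psi((y-y_j)/\delta_j)$ by an affine function. Let
$\bar x_j:=V'(y_j)$. Taking Legendre transforms, we obtain
\begin{equation}\label{slab}
u(x)=\delta_jw_j\,\Pi\Big(\frac{x_1-\bar x_j}{w_j}\Big)+\text{quadratic}
\qquad\text{for }x_1\in V'(I_j)=\bar x_j+w_j\big[-\tfrac12,m_j-\tfrac12\big].
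\end{equation}
Lemma \ref{L:ripple} now gives
\[
w_j^{-s}\,\omega_r(u,w_j/2)_p\gs\delta_jw_j^{1-s}(m_jw_j)^{1/p}
=2^{\,j(s-2)(s-1/p)+o(j)},
\]
which is unbounded for $p>1/s$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Here the ripple is confined to a thin tube, which the evolution spreads over a
region of unit size. Let $\mu:=d-(s-1)q'$. The condition $q'<q$ means
$\mu>1/s$. After increasing $q'$ we may also assume $\mu<1$, which implies
$q'>\tau$.

\step{1} For small $\rho>0$ we set
\[
\ell:=\rho^{1-\mu},\qquad
\delta:=\rho^{1+\mu/(s-2)},\qquad
\kappa:=1+\ell^{-1},\qquad w:=\kappa\delta .
\]
Thus $\delta\ll\rho\ll\ell\ll1$ and $\delta^{s-2}=\rho^{s-1}/\ell$. Let $G$ be a
smooth function on $[0,\infty)$ with $G(a)=a^2/2$ for $a\le1$, $G(a)\ge a/2$ for
$a\ge1$, and $G(a)=a$ for $a\ge2$. We define $f_\rho:=f^1+f^2+f^3$ by
\[
f^1:=\chi(|y|)\,\ell\,G\Big(\frac{|y|}\ell\Big),\qquad
f^2:=\chi\Big(\frac{|y|}\ell\Big)\rho\,G\Big(\frac{|y'|}\rho\Big),\qquad
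f^3:=\chi\Big(\frac{|y|}\ell\Big)\chi\Big(\frac{|y'|}\rho\Big)
\kappa\delta^2\psi\Big(\frac{y_1}\delta\Big).
\]
The function $f_\rho$ is smooth and nonnegative, is supported in $|y|\le2$, and
vanishes at the origin. Its Lipschitz constant is bounded uniformly in $\rho$.

\step{2} Suppose that $|f|\ls A$ and $|D^rf|\ls Aa^{-r}$, and that the support
of $f$ has measure $\ls v$. Then
$\|\Delta_h^rf\|_{L_{q'}}\ls A\min\{1,(|h|/a)^r\}v^{1/q'}$, whence
\begin{equation}\label{atom}
|f|_{B^s_\theta(L_{q'})}\ls Aa^{-s}v^{1/q'} .
\end{equation}
We split $f^1$ by a smooth dyadic partition of unity in $|y|$, at the scales
$\ell\le a\ls1$. The parts have $A=a$ and $v=a^d$, so the right-hand side of
\eqref{atom} equals $a^{\mu/q'}$. We split $f^2$ likewise in $|y'|$, at the
scales $\rho\le a\ls\ell$. Now $A=a$ and $v=\ell a^{d-1}$, which gives
$(\rho/a)^{(1-\mu)/q'}$. For $f^3$ we have $A=\delta^2/\ell$, $a=\delta$ and
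$v=\ell\rho^{d-1}$, which gives $1$.

The $\theta$-th powers of these bounds have a sum $\ls1$. Replacing $f$ by
$R^2f(\cdot/R)$ multiplies the right-hand side of \eqref{atom} by
$R^{1+\mu/q'}$. For small $R$, the periodic extension of the rescaled function
therefore satisfies
\begin{equation}\label{block}
\big|R^2f_\rho(\cdot/R)\big|_{B^s_\theta(L_{q'})}\ls R,
\end{equation}
uniformly in $\rho$.

\step{3} Let $U_\rho$ be the solution with datum $f_\rho$, let
$V:=f_\rho+|\cdot|^2/2$, and let $|x|\le\frac14$. We locate the minimizers of
$V(y)-x\cdot y$, a function that vanishes at $y=0$. If $|y|\ge\ell$, then
$V(y)\ge|y|/2$, so $y$ is not a minimizer. If $|y|<\ell$ and $|y'|\ge\rho$, then
replacing $y$ by $(y_1,0)$ lowers the value by at least
$|y'|/4-\kappa\delta^2\max\psi$, which is positive for small $\rho$.

All minimizers thus lie in the tube $T:=\{|y|<\ell,\ |y'|<\rho\}$. There $V$
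coincides with
\[
V_\circ(y):=\kappa\delta^2\Psi(y_1/\delta)+\tfrac12(\kappa+\rho^{-1})|y'|^2 .
\]
The minimizers of $V_\circ(y)-x\cdot y$ over $\R^d$ satisfy $|y'|\le\rho/4$ and
$|y_1-x_1/\kappa|\ls\delta$, so they lie in $T$ as well. The two minima
therefore agree, and
\begin{equation}\label{U}
U_\rho(x)=\kappa\delta^2\,\Pi(x_1/w)+\text{quadratic}
\qquad\text{for }|x|\le\tfrac14 .
\end{equation}
Note that $w\to0$ as $\rho\to0$, and that
$\kappa\delta^2w^{-s}\approx\ell^{s-1}\delta^{2-s}=\rho^{1-s\mu}$.

\step{4} We take $\rho_j:=2^{-j}$ and disjoint balls
$B(z_j,2\gamma_j)\subset\Omega$. Let $u_0$ be the periodic extension of
\[
\sum_{j\ge j_0}\gamma_j^2\,f_{\rho_j}\Big(\frac{\cdot-z_j}{\gamma_j}\Big).
\]
It is Lipschitz, and it belongs to $B^s_\theta(L_{q'})$ by \eqref{block}.

Let $|x-z_j|\le\gamma_j/4$. Since $u_0\ge0=u_0(z_j)$, every minimizer in
\eqref{HL} is within $\gamma_j/4$ of $x$. The same holds when $u_0$ is replaced
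by its $j$-th summand. Hence $u(x)=\gamma_j^2U_{\rho_j}((x-z_j)/\gamma_j)$. Let
$h_j$ be $\gamma_j/2$ times the wavelength $w$ that corresponds to $\rho_j$.
Lemma \ref{L:ripple} and \eqref{U} give
\[
h_j^{-s}\,\omega_r(u,h_j)_p\gs\gamma_j^{2-s+d/p}\rho_j^{1-s\mu}
=2^{\,j(s\mu-1)+o(j)} .
\]
This is unbounded for every $p$, because $s\mu>1$.
\end{proof}

\begin{corollary}[No invariant Besov space]
Let $d\ge2$, $s>2$ and $0<p,\theta\le\infty$. The class
$W^1_\infty\cap B^s_\theta(L_p)$ is not invariant under \eqref{HJ} with
$H(\xi)=|\xi|^2/2$.
\end{corollary}
\begin{proof}
If $p>\tau$ we use Theorem \ref{T:optimal}(a). Otherwise $p\le\tau<q$, and we
use part (b) with $q'=p$.
\end{proof}

%======================================================================
\section{Approximation Rates}\label{S:rates}
%======================================================================

Fix a polynomial degree $n\ge1$ and an initial triangulation of $\Omega$ that is
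admissible for newest vertex bisection. Let $\cE_N(f)$ be the best
$L_1(\Omega)$ error in approximating $f$ by continuous piecewise polynomials of
degree $\le n$, over all conforming refinements with at most $N$ simplices.
Vector fields are approximated componentwise on a common mesh.

The direct theorem of \cite{BDDP,GM}, in the form stated in \cite[\S2.2]{Ga},
asserts that
\begin{equation}\label{direct}
f\in B^\alpha_p(L_p),\quad 0<p\le1,\quad
d\Big(\frac1p-1\Big)<\alpha<n+\frac1p
\quad\Longrightarrow\quad\cE_N(f)=O(N^{-\alpha/d}).
\end{equation}
It extends to vector fields, because the cardinality of an overlay of meshes is
bounded by the sum of their cardinalities.

\begin{theorem}[Sharp adaptive rate]\label{T:rate}
Let $\nu_*:=\big(d-1+\frac1{s-1}\big)^{-1}$. Under the hypotheses of Theorem
\ref{T:main} or Theorem \ref{T:Tonelli},
\[
\cE_N(\nabla u)=O(N^{-\nu})\qquad\text{for every }\nu<\nu_* .
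\]
The solution of Theorem \ref{T:optimal}{\rm(a)} satisfies
$\cE_N(\nabla u)\ge N^{-\nu_*-o(1)}$. This lower bound holds even for
discontinuous piecewise polynomials on any uniformly shape regular family of
simplicial partitions.
\end{theorem}
\begin{proof}
\step{1} We start with the upper bound. Theorem \ref{T:main} gives
$\omega_r(\nabla u,\delta)_\tau=O(\delta^{s-1})$, and $\nabla u\in BV$ gives
$\omega_r(\nabla u,\delta)_1=O(\delta)$. For $0<\vartheta<1$, H\"older's
inequality yields $\nabla u\in B^\alpha_\infty(L_p)$ with
\[
\frac1p=1+\vartheta(s-1),\qquad\alpha=1+\vartheta(s-2)<\frac1p .
\]
The inequality $\alpha>d(1/p-1)$ is equivalent to
$\vartheta<\vartheta_*:=\big(1+(d-1)(s-1)\big)^{-1}$. For such $\vartheta$ we
lower $\alpha$ slightly and apply \eqref{direct}. As
$\vartheta\uparrow\vartheta_*$, the exponent $\alpha/d$ tends to
$\vartheta_*(s-1)=\nu_*$. For Tonelli Hamiltonians we argue in the same way with
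Theorem \ref{T:Tonelli}, and use that $\nu_*$ is continuous in $s$.

\step{2} We turn to the lower bound. The intervals $V'(I_j)$ in \eqref{slab}
have disjoint interiors and lie in an interval of length one. Hence, for large
$j$, an integer translate $S$ of the slab $V'(I_j)\times(0,1)^{d-1}$ is contained
in $\overline\Omega$. Its thickness is $b:=m_jw_j$.

Consider a shape regular partition into at most $N$ simplices $T$ of diameters
$h_T$. Let $k(x')$ be the number of simplices that meet the segment of $S$ with
transversal coordinate $x'$. A simplex with $h_T\ge b$ that meets this segment
contains a ball of radius $\gs b$ within distance $b$ of it, so there are $\ls1$
such simplices. The simplices with $h_T<b$ that meet $S$ satisfy
$\sum h_T^d\ls b$. H\"older's inequality then gives
\[
\int k(x')\,dx'\ls1+\sum h_T^{d-1}\ls1+N^{1/d}b^{1-1/d}.
\]
For large $j$, the left-hand side is therefore at most $m_j/4$ provided
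$N\le N_j:=c_0m_jw_j^{1-d}$, with $c_0>0$ small.

\step{3} Each segment contains $m_j-1$ periods that are centered at a jump of
$\Pi'$. At least $m_j-1-2k(x')$ of them lie in a single simplex. On such a
period the approximation is a polynomial of degree $\le n$ in $x_1$. By
\eqref{slab}, $\partial_1u$ is the sum of $\delta_j\Pi'((x_1-\bar x_j)/w_j)$ and
an affine function. Since $\Pi'$ has a jump, the $L_1$ error on the period is
$\gs\delta_jw_j$. Integrating in $x'$, we obtain
\[
\cE_N(\nabla u)\gs\delta_jw_jm_j=2^{-j(s-1)+o(j)}
\qquad\text{for }N\le N_j=2^{\,j(1+(d-1)(s-1))+o(j)} .
\]
Given $N$, we take the least $j$ with $N_j\ge N$. The ratio of the two exponents
is $\nu_*$, which proves the lower bound.
\end{proof}

%======================================================================
\section{Semialgebraic Functions and Besov Spaces}\label{S:inverse}
%======================================================================

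It remains to prove the criterion used in \S\ref{S:propagation}. The argument
combines a telescoping sum with an inverse estimate for algebraic functions, and
follows the scheme of \cite{DL90}.

\subsection{An Inverse Estimate}

\begin{lemma}[Uniform finiteness]\label{L:finite}
Let $F$ be the difference of two elementary functions of order $m$. Then $\R$
splits into at most $C(m,r)$ points and open intervals such that, on each
interval, $F$ is of class $C^{r+1}$ and each of $F,F',\dots,F^{(r+1)}$ is
positive, negative, or identically zero.
\end{lemma}
\begin{proof}
By the Tarski--Seidenberg theorem, $F$ is a semialgebraic function of $\sigma$
and of the coefficients of the two polynomials jointly. The same is true of its
$\sigma$-derivatives, wherever they exist. The $C^{r+1}$ cell decomposition
theorem \cite[Chapter 7]{vdD}, with $\sigma$ as the last coordinate, partitions
the joint space into finitely many cells. On each cell $F$ is of class $C^{r+1}$,
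and each of these derivatives is either undefined or of constant sign. For fixed
coefficients, the fiber of a cell is empty, a point, or an open interval.
\end{proof}

\begin{lemma}[Inverse estimate]\label{L:inverse}
Let $F$ be as in Lemma \ref{L:finite}, let $I$ be a bounded interval, and let
$1/r<p\le1$. Then, for all $h>0$,
\[
\int_\R\big|\Delta_h^r(F\mathbf 1_I)\big|^p\le C(m,r,p)\,h\,\|F\|_{L_\infty(I)}^p .
\]
\end{lemma}
\begin{proof}
We normalize $\|F\|_{L_\infty(I)}=1$. By Lemma \ref{L:finite} and the
subadditivity of $|\cdot|^p$, we may assume that $F\in C^r(I)$ and that
$|F^{(r)}|$ is monotone on $I$.

Let $\sigma\in I$ have distance $a$ from $\partial I$. On an interval of length
$a/2$ with endpoint $\sigma$ we have $|F^{(r)}|\ge|F^{(r)}(\sigma)|$. The $r$-th
difference across this interval is at most $2^r$ in modulus, and it equals
$(a/2r)^r$ times a value of $F^{(r)}$ there. Hence $|F^{(r)}(\sigma)|\ls a^{-r}$.

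The points within $2rh$ of $\partial I$ contribute $\ls h$ to the integral. At
the other points of $I$ we have $|\Delta_h^rF(\sigma)|\ls(h/a)^r$, and elsewhere
the integrand vanishes. Since $rp>1$, we have
$\int_{2rh}^\infty(h/a)^{rp}\,da\ls h$, and the estimate follows.
\end{proof}

\subsection{A Regularity Criterion}

We use the segments $x_z(J)$, $z\in Z_e$, of \S\ref{S:counting} and the
tolerances $\eps_k\approx2^{-k}$.

\begin{proposition}[Regularity from approximation along lines]\label{P:criterion}
Let $u$ be Lipschitz and periodic, let $1<\alpha<r$, and set $p:=1/\alpha$.
Suppose that for every unit vector $e$ there are measurable functions $n_k$ on
$Z_e$ with
\[
\sum_{k\ge0}\eps_k^p\int_{Z_e}n_k(z)\,dz\le\Sigma .
\]
Suppose also that, for all $k$ and almost all $z$, there is a function $W_k$
with at most $n_k(z)$ pieces of a fixed order such that
$\|u\circ x_z-W_k\|_{L_\infty(J)}\ls\eps_k$. Then
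\[
|u|_{B^\alpha_\infty(L_p)}+|\nabla u|_{B^{\alpha-1}_\infty(L_p)}\ls\Sigma^\alpha .
\]
\end{proposition}
\begin{proof}
\step{1} Let $W_{-1}:=u(0)$ and $n_{-1}:=1$. Almost everywhere on $J$,
\[
u\circ x_z=W_{-1}+\sum_{k\ge0}(W_k-W_{k-1}).
\]
The $k$-th term is a sum of at most $n_k(z)+n_{k-1}(z)$ functions $F\mathbf 1_I$
as in Lemma \ref{L:inverse}, each of size $\ls\eps_k$. For $0<h\le1/r$, that
lemma and the subadditivity of $|\cdot|^p$ give
\[
\int_{-\sqrt d}^{\sqrt d}\big|\Delta_h^r(u\circ x_z)\big|^p\,d\sigma
\ls h\sum_{k\ge0}\eps_k^p\,n_k(z).
\]
Integrating over $Z_e$, we obtain $\|\Delta_{he}^ru\|_{L_p(\Omega)}^p\ls h\Sigma$.
This also holds for $1/r<h\le1$, because $u$ is Lipschitz and $\Sigma\gs1$. As
$e$ is arbitrary,
\begin{equation}\label{modulus}
\omega_r(u,h)_p\ls\Sigma^\alpha h^\alpha\qquad\text{for }0<h\le1 .
\end{equation}

\step{2} To pass to the gradient, we consider the difference quotient
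\[
\mathcal D_h:=\frac1h\sum_{i=1}^{r-1}\frac{(-1)^{i-1}}i\,\Delta_{he}^i ,
\]
which agrees with $\partial_e$ on polynomials of degree $<r$. The operator
$h(\mathcal D_h-\mathcal D_{h/2})$ is a polynomial, independent of $h$, in the
translation by $he/2$. It annihilates polynomials of degree $<r$, so it is
divisible by $\Delta_{he/2}^r$. Together with \eqref{modulus} and periodicity,
this gives
\[
\|\mathcal D_hu-\mathcal D_{h/2}u\|_{L_p(\Omega)}\ls\Sigma^\alpha h^{\alpha-1}.
\]
We have $\mathcal D_hu\to\partial_eu$ as $h\to0$ wherever $u$ is differentiable.
Since $\alpha>1$, summing $p$-th powers over $h,h/2,h/4,\dots$ yields
$\|\partial_eu-\mathcal D_hu\|_{L_p(\Omega)}\ls\Sigma^\alpha h^{\alpha-1}$.
Finally, $\mathcal D_h$ commutes with differences, whence
\[
\omega_r(\partial_eu,h)_p
\ls\|\partial_eu-\mathcal D_hu\|_{L_p(\Omega)}+h^{-1}\omega_r(u,h)_p
\ls\Sigma^\alpha h^{\alpha-1}.
\qedhere
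\]
\end{proof}

\end{document}
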